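\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\FF}{\mathcal{FF}_N}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{Random walks on $\Out(F_N)$ and the fundamental inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Guivarc'h's inequality between entropy, drift and growth is strict for every word metric and every finitely supported generating random walk on an acylindrically hyperbolic group whose Morse boundary contains a continuum. As an application of the proof, the inequality is always strict on $\Out(F_N)$ for $N\ge 4$.

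\noindent{\bf MSC classes:} 20F67, 20E36, 20F69, 60G50, 60J50
\end{abstract}
\maketitle

\section{Introduction}

One can choose a long element of a finitely generated group $G$ either uniformly from a ball or by running a random walk. Three numbers compare these choices. Let $S$ be a finite symmetric generating set, with word length $|\cdot|$ and balls $B(n)$. Let $\mu$ be an \emph{admissible} probability measure, by which we mean that its support is finite and generates $G$ as a semigroup. Let $(Z_n)$ be the $\mu$-random walk. The \emph{growth}, \emph{drift} and \emph{entropy} are
\[
v=\lim_n\frac{\log\#B(n)}{n},\qquad \ell=\lim_n\frac{\E|Z_n|}{n},\qquad h=\lim_n\frac{-\E\log\mu^{*n}(Z_n)}{n}.
\]
At time $n$ the walk is spread over about $e^{hn}$ elements of a ball with about $e^{\ell vn}$ elements. This gives the \emph{fundamental inequality} $h\le\ell v$ of Y. Guivarc'h \cite{Gu}.

A. Vershik \cite{Ve} raised the problem of deciding when equality holds, that is, when a random walk samples the balls faithfully on the exponential scale. It holds for the simple random walk on a basis of a free group. S. Gou\"ezel, F. Math\'eus and F. Maucourant proved that it never holds on a hyperbolic group that is not virtually free \cite{GMM}. We extend their theorem to acylindrically hyperbolic groups. Below, a \emph{continuum} is a compact connected set with more than one point.

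\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated acylindrically hyperbolic group whose Morse boundary contains a continuum. Then $h<\ell v$ for every finite generating set $S$ and every admissible measure $\mu$.
\end{theorem}

For a hyperbolic group, the hypothesis says exactly that $G$ is not virtually free. It holds whenever $G$ has a stable subgroup that is not virtually free. The proof uses only a consequence of it, the existence of \emph{Morse chains} (Definition \ref{dfn:chain}). We construct such chains in outer automorphism groups of free groups and obtain:

\begin{thm}\label{thm:out}
Let $N\ge4$. Then $h<\ell v$ for every finite generating set and every admissible measure on $\Out(F_N)$.
\end{thm}

To our knowledge, this was not known for any $N\ge 3$. The main step is a rigidity theorem that needs no assumption on the Morse boundary. Let $d_\mu(x,y)$ be minus the logarithm of the probability that the walk started at $x$ ever visits $y$, and put
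\[
\tau_S(g)=\lim_k\frac{|g^k|}{k},\qquad \tau_\mu(g)=\lim_k\frac{d_\mu(e,g^k)}{k}.
\]

\begin{thm}\label{thm:rigid}
Let $G$ be a finitely generated acylindrically hyperbolic group, and suppose that $h=\ell v$ for some $S$ and some admissible $\mu$. Then $\tau_\mu(\psi)=v\,\tau_S(\psi)$ for every $\psi\in G$ that is loxodromic in some acylindrical action of $G$ on a hyperbolic space.
\end{thm}

\subsection{Comparison with other groups}
Some negative curvature is needed: the standard simple random walk on $F_2\times\Z$ has $\ell=1/3$, $v=\log3$ and $h=\ell v$. Beyond hyperbolic groups, M. Dussaule and I. Gekhtman proved strictness for several classes of relatively hyperbolic groups, including those with virtually abelian parabolic subgroups that are not virtually free \cite{DG}.

Both \cite{GMM} and \cite{DG} first show that equality forces $d_\mu$ to lie at bounded distance from a multiple of the word metric; see also \cite{BHM}. That step uses Ancona inequalities along all geodesics, or at all their transition points. No such inequality is known in $\Out(F_N)$. We replace the step by a counting argument. We compute how often a power $\psi^k$ occurs in $Z_n$ in two ways. Probability gives the frequency $e^{-k\tau_\mu(\psi)}$, and maximality of the entropy gives $e^{-kv\tau_S(\psi)}$, both up to factors $e^{o(k)}$. Ancona inequalities are then needed only along Morse geodesics.

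Several ideas are borrowed. The final contradiction, between the arithmetic of a word metric and the connectedness of a boundary, is that of \cite{GMM}. Inserting loxodromic segments into geodesics is the method of I. Choi \cite{Ch}, and Lemma \ref{lem:cross} is a form of A. Sisto's geometric separation \cite{Si}. Weak Ancona inequalities along Morse geodesics are in \cite{CDG,LY}. The idea of moving a marked point along a pseudo-Anosov axis comes from C. Leininger and S. Schleimer \cite{LS}. Surfaces were used to build paths in the boundary of the free factor graph, in high rank, in \cite{BCH}.

\subsection{The counting side}
Choi proved that Morse elements are generic in the balls of any acylindrically hyperbolic group, and that fully irreducible elements are generic in $\Out(F_N)$ \cite{Ch}. L. Ding and W. Yang then proved exponential genericity of WPD elements \cite{DY}. Analogous statements for random walks were known earlier \cite{MT}. Our results show that, although the two models agree on such properties, they live on very different sets.

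\begin{cor}\label{cor:neg}
In the setting of Theorem \ref{thm:main} or \ref{thm:out}, there are $\epsilon>0$ and $A\subseteq G$ such that $\#(A\cap B(m))\le e^{-\epsilon m}\#B(m)$ for all large $m$, while almost surely $Z_n\in A$ for all large $n$.
\end{cor}

Indeed, let $A$ be the union over $n$ of the sets $\{x:|x|\ge(\ell-\eta)n,\ \mu^{*n}(x)\ge e^{-(h+\eta)n}\}$. Its growth rate is at most $(h+\eta)/(\ell-\eta)$, which is less than $v$ for small $\eta>0$. The walk eventually lies in $A$ by Fact \ref{fact:walk}(1).

\subsection{Open questions}
We do not settle Vershik's problem for all acylindrically hyperbolic groups. Theorem \ref{thm:rigid} applies to all of them, but our last step says nothing when the Morse boundary is totally disconnected.

\begin{question}
Is an acylindrically hyperbolic group with $h=\ell v$ for some $S$ and some admissible $\mu$ virtually free?
\end{question}

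The group $\Out(F_2)$ is virtually free. Our construction does not reach rank $3$, because the closed surface of Euler characteristic $-1$ carries no pseudo-Anosov map.

\begin{question}
Does Theorem \ref{thm:out} hold for $N=3$?
\end{question}

\subsection{Plans}
Section \ref{sec:prelim} lists the facts that we use. Section \ref{sec:morse} studies word geodesics and the Green function near Morse paths. Theorems \ref{thm:rigid}, \ref{thm:main} and \ref{thm:out} are proved in Sections \ref{sec:rigid}, \ref{sec:main} and \ref{sec:out}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is finitely generated and acylindrically hyperbolic, hence non-amenable, and $S$ and $\mu$ are fixed. We write $d$ for the word metric, $B(x,r)$ for its balls and $(x,y)_z$ for its Gromov product. The letters $c$ and $C$ denote positive constants that may change from line to line.

The \emph{Green function} $\Gr(x,y)=\sum_{n\ge0}\mu^{*n}(x^{-1}y)$ is the total weight of the trajectories from $x$ to $y$. We have $\Gr(x,y)=\Gr(e,e)e^{-d_\mu(x,y)}$, and $d_\mu$ satisfies the triangle inequality.

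\begin{fact}\label{fact:walk}
There are $C_0>0$ and $\rho<1$ such that:
\begin{enumerate}
\item Almost surely $|Z_n|/n\to\ell$ and $-\frac1n\log\mu^{*n}(Z_n)\to h$ \cite{KV}.
\item $\mu^{*n}(g)\le C_0\rho^n$ for all $g$ and $n$ \cite{DGu}. Hence $d_\mu\ge c\,d-C$.
\item Moving either argument of $\Gr$ by one generator changes its value by a factor at most $e^{C_0}$.
\item Every $\mu$-harmonic function $\K\ge0$ satisfies $\K(x)\ge e^{-d_\mu(x,y)}\K(y)$.
\end{enumerate}
\end{fact}

A geodesic is \emph{$M$-Morse} if every $(\lambda,\lambda)$-quasi-geodesic with endpoints on it stays in its $M(\lambda)$-neighborhood. Let $G^M$ be the set of elements joined to $e$ by an $M$-Morse geodesic.

\begin{fact}\label{fact:morse}
The following hold, with constants and gauges depending only on $M$.
\begin{enumerate}
\item \cite[Proposition 4.2]{ACGH} Let $\pi$ be a nearest point projection to an $M$-Morse geodesic $\gamma$. For each $\epsilon>0$ there is $R_0$ such that $d(\pi x,\pi x')\le\epsilon\, d(x,\gamma)$ whenever $d(x,\gamma)\ge R_0$ and $d(x,x')\le d(x,\gamma)$.
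\item \cite{Co,CH} Subsegments of $M$-Morse geodesics are uniformly Morse. A geodesic triangle with two $M$-Morse sides is uniformly slim, and its third side is uniformly Morse. The metric space $(G^M,d)$ is Gromov hyperbolic.
\end{enumerate}
\end{fact}

By (2), the geodesics among boundedly many points of $G^M$ are arranged as in a tree, up to a bounded error.

\begin{dfn}\label{dfn:chain}
We say that $G$ has \emph{Morse chains} if there are $M$ and $T_0$ such that, for every $T'$, there are $y_0,\dots,y_m\in G^M$ with $(y_i,y_{i+1})_e\ge T'$ for all $i$ and $(y_0,y_m)_e\le T_0$.
\end{dfn}

A compact subset of the Morse boundary lies in the Gromov boundary of some $G^M$ \cite{CD,CH}. Two points of a connected metric space are joined by arbitrarily fine chains. Hence $G$ has Morse chains if its Morse boundary contains a continuum.

Now let $G$ act on a $\delta$-hyperbolic graph $X$ with basepoint $o$. We write $\|g\|=d_X(o,go)$, and $\langle x,y\rangle_z$ for the Gromov product in $X$ of $xo$ and $yo$ at $zo$. The action is \emph{acylindrical} if for every $r$ there are $L$ and $C$ such that, for any two points at distance at least $L$, at most $C$ elements move both by at most $r$. An element that is loxodromic in some acylindrical action is loxodromic in a non-elementary acylindrical action on a countable graph \cite{Os}. Unless we say otherwise, $X$ denotes such a graph.

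\begin{fact}[{\cite{Ma,MT}}]\label{fact:MT}
For all $n$, $t$ and $x\in G$,
\[
\Prob(\|Z_n\|\le cn)\le Ce^{-cn},\qquad \Prob(\langle x,Z_n\rangle_e\ge t)\le Ce^{-ct}.
\]
Almost surely $Z_no$ converges to a point of $\partial X$, whose law has no atoms. The same holds for the reflected walk.
\end{fact}

The next fact is the usual extension lemma, cf.\ \cite{Ya,Ch}.

\begin{fact}\label{fact:glue}
Let $\psi$ be loxodromic. There are a finite set $Q\subseteq G$ and constants $E_0,k_0$ with the following property. For any $x_0,\dots,x_m\in G$ there are $g_i\in Qx_iQ$ such that, for $k\ge k_0$, any three prefixes $p,p',p''$ of
\[
y=g_0\cdot\psi^k\cdot g_1\cdots\psi^k\cdot g_m,
\]
taken in order, satisfy $\langle p,p''\rangle_{p'}\le E_0$.
\end{fact}

Here a prefix is a product of initial factors. To see the fact, take $s$ fixing neither endpoint $\psi^\pm$ and let $Q=\{e,s^{\pm1}\}$. Choose $q'\in\{e,s\}$ so that $x_i^{-1}$ and $q'\psi^+$ have bounded Gromov product at $e$. Then choose $q^{-1}\in\{e,s\}$ so that $q^{-1}\psi^-$ and $x_iq'\psi^+$ do too. For $g_i=qx_iq'$, the points $\psi^{-k},e,g_i,g_i\psi^k$ lie in order near a geodesic of $X$. The local-to-global principle finishes the argument.

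Finally, given a geodesic $\sigma=[ao,bo]$, define the \emph{height} $\theta(g)=\langle g,b\rangle_a$. Up to $O(\delta)$, it is the position of the projection of $go$ to $\sigma$, and $|\theta(g)-\theta(g')|\le d_X(go,g'o)$. A pair $(g,g')$ \emph{spans} an interval $[s,s']$ if $\theta(g)\le s$ and $\theta(g')\ge s'$. In that case $[go,g'o]$ passes within $\delta'$ of $\sigma(s+\delta')$ and then of $\sigma(s'-\delta')$, provided $s'-s$ is large. Here $\delta'$ depends only on $\delta$.

\section{Morse paths and the Green function}\label{sec:morse}

\begin{lem}\label{lem:cross}
There is $L$ such that for every $K$ there is $R$ with the following property. If $d(g,g')\le K$ and $d(p,p')\le K$, and both pairs span the same interval of length $L$ for some $\sigma$, then $d(g,p)\le R$.
\end{lem}

\begin{proof}
The geodesics $[go,g'o]$ and $[po,p'o]$ contain subsegments of length at least $L-4\delta'$ whose corresponding endpoints are $2\delta'$-close. Record $g^{-1}g'$, $p^{-1}p'$, and the positions of these endpoints to the nearest integer. There are finitely many records for a given $K$.

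For a fixed record, $p^{-1}g$ sends two fixed points of $X$, at distance at least $L-4\delta'-2$, to within $2\delta'+2$ of two other fixed points. If $L$ is large in terms of $\delta'$ and the action, acylindricity leaves finitely many possibilities for $p^{-1}g$.
\end{proof}

A \emph{path} is a sequence in $G$ whose steps have bounded word length. Let $A$ bound the length in $X$ of the steps of the paths under discussion. Suppose that the endpoints of a path span $J=[s,s+L]$. Its \emph{crossing} of $J$ is the subpath that ends at the first point of height at least $s+L$ and starts at the last earlier point of height at most $s$. A \emph{row} is a family of consecutive intervals of length $L$ separated by gaps of length $A$. The crossings of the intervals of a row occur in order and share no step.

\begin{lem}\label{lem:anchor}
For every $r$ there is $R$ with the following property. Let $(p_t)_{-a\le t\le b}$ be a path with steps of word length at most $r$, such that
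\[
d_X(p_0o,p_to)\ge|t|/r-r\quad\text{for all }t,\qquad \langle p_{-s},p_t\rangle_{p_0}\le r\quad\text{for }s,t\ge0 .
\]
Then every word geodesic from $p_{-a}$ to $p_b$ meets $B(p_0,R)$.
\end{lem}

\begin{proof}
Use heights for $\sigma=[p_{-a}o,p_bo]$. For small $\epsilon>0$, the function $e^{-\epsilon\langle\cdot,\cdot\rangle_{p_0}}$ is comparable to one that satisfies the triangle inequality. Summing a geometric series gives $\langle p_t,p_b\rangle_{p_0}\ge t/r-C$ for $t\ge0$. Since $p_0o$ is close to $\sigma$, we get $\theta(p_t)-\theta(p_0)\ge t/r-C$. Similarly $\theta(p_0)-\theta(p_{-t})\ge t/r-C$.

Take a maximal row $(J_i)$ in $[0,|\sigma|]$ with $J_0$ starting at $\theta(p_0)$. (If there is no room for $J_0$, then $p_b$ is close to $p_0$ and we are done.) The path crosses $J_i$ during times $|t|\le C(|i|+1)$. Call $i$ \emph{quick} if the path crosses $J_i$ in at most $K_1$ steps and the geodesic crosses it in at most $K_2$ steps. At a quick index, the two crossings are within some distance $R'$ of each other by Lemma \ref{lem:cross}.

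Let $-I_1$ and $I_2$ be the negative and positive quick indices closest to $0$. If one of them does not exist, use the first index outside the row on that side, together with the common endpoint of the path and the geodesic. Put $I=I_1+I_2$. We obtain two points of the geodesic within $R'+C_1I$ of $p_0$, where $C_1$ depends only on $r$.

Between these points, the geodesic crosses every $J_i$ with $-I_1<i<I_2$. The path spends at most $C_2I$ steps on these intervals, where $C_2$ depends only on $r$. With $K_1=4C_2$, at most $I/4$ of them take the path more than $K_1$ steps. Each of the others, except $J_0$, takes the geodesic more than $K_2$ steps. Therefore
\[
K_2(3I/4-2)\le2R'+2C_1I .
\]
With $K_2=4C_1$, this bounds $I$.
\end{proof}

The following criterion is standard, cf.\ \cite{Si,ADT}. In it, the action need not be acylindrical.

\begin{lem}\label{lem:criterion}
Let $P$ be a path with steps of word length at most $r$ whose orbit in $X$ is an $(r,r)$-quasi-geodesic. Use heights for the geodesic joining the ends of this orbit. Suppose that there is $D$ such that for every $K$ there is $R$ with
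\begin{equation}\label{eqn:contract}
d(g,P)\ge R\ \text{ and }\ d(g,g')\le K\quad\Longrightarrow\quad|\theta(g)-\theta(g')|\le D .
\end{equation}
Then a word geodesic between two points of $P$ is Morse and lies at bounded Hausdorff distance from the corresponding subpath. The bounds depend only on $r$, $D$ and the function $K\mapsto R$. If the action is acylindrical, then \eqref{eqn:contract} holds with data depending only on $r$.
\end{lem}

\begin{proof}
Consider an edge path with endpoints on $P$ in which each subpath of length $t$ has endpoints at distance at least $t/\lambda-\lambda$. Take a maximal subpath outside the $R$-neighborhood of $P$, of length $t$. Its endpoints have heights differing by at most $D(t/K+1)+C$. They are $(R+1)$-close to $P$, so their distance is at most $CDt/K+C(R+D+1)$. For $K\ge2\lambda CD$ this bounds $t$. Thus $P$ is a Morse quasi-geodesic, and the first assertion follows.

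For the last assertion, note that $P$ crosses every interval of length $L$ in boundedly many steps. By Lemma \ref{lem:cross}, we may take $D=L$.
\end{proof}

We now turn to the Green function. We need the following refinement of the weak Ancona inequality.

\begin{lem}\label{lem:ancona}
For every $M$ there are $C$ and a function $t_0$, with $t_0(0)=0$, such that the following holds. Let $\gamma:[0,T]\to G$ be an $M$-Morse geodesic, let $w\in G$, and let $y=\gamma(T)$ and $z=\gamma(t)$, where $t\ge t_0(d(w,\gamma(0)))$. Then
\[
\Gr(w,y)\le C\,\Gr(w,z)\Gr(z,y).
\]
Moreover, the trajectories from $w$ to $y$ that avoid $B(z,R)$ have total weight at most $Ce^{-R}\Gr(w,z)\Gr(z,y)$.
\end{lem}

\begin{proof}
The case $w=z$ is trivial, so assume $t>2D$, where $D=d(w,\gamma(0))$. Let $r$ bound the word length on $\supp\mu$, and let $\pi:G\to\{0,\dots,T\}$ be a nearest point projection. Take $\epsilon\le1$ and $R_0\ge r$ as in Fact \ref{fact:morse}(1), and let $U$ be the $R_0$-neighborhood of $\gamma$.

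Consider a trajectory of $n$ steps from $a$ to $b$ whose interior points avoid $U$. After the first step, cut it into pieces, so that a piece starting at $x$ has $\lfloor d(x,\gamma)/r\rfloor$ steps; the last piece may be shorter. Applying Fact \ref{fact:morse}(1) to each piece gives
\[
|\pi(a)-\pi(b)|\le3\epsilon rn+3d(a,\gamma)+2r.
\]
Fix $\epsilon$ small enough. By Fact \ref{fact:walk}(2), the total weight $J(a,b)$ of such trajectories satisfies
\[
J(a,b)\le C_a\,e^{-(C_0+2)|\pi(a)-\pi(b)|},
\]
where $C_a$ depends only on $M$ and an upper bound for $d(a,\gamma)$.

Given a trajectory from $w$ to $y$, let $b$ be its first point in $U$ with $\pi(b)\ge t$. Suppose first that it visits $U$ earlier, and let $a$ be the preceding visit. Put $j=\pi(b)-\pi(a)$. Then $d(a,z)+d(z,b)\le j+2R_0$, so by Fact \ref{fact:walk}(3),
\[
\Gr(w,a)J(a,b)\Gr(b,y)\le Ce^{-2j}\Gr(w,z)\Gr(z,y).
\]
There are at most $Cj$ pairs $(a,b)$ for each $j$. If the trajectory avoids $B(z,R)$, then $j\ge2R-2R_0$. Summing over $j$ gives both bounds for these trajectories.

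For the remaining trajectories, $b$ is the first visit to $U$. This requires $D>0$. We have $\pi(w)\le2D$ and $\Gr(w,z)\ge e^{-C_0(D+t)}$. Hence
\[
J(w,b)\Gr(b,y)\le C_D\,e^{-2\pi(b)}\Gr(w,z)\Gr(z,y).
\]
Here $\pi(b)\ge t$, and $\pi(b)\ge t+R-R_0$ if the trajectory avoids $B(z,R)$. Choose $t_0(D)$ so that $C_De^{-2t_0(D)}\le1$ and sum over $b$.
\end{proof}

In particular, $d_\mu$ is additive along $M$-Morse geodesics up to a bounded error. The first half of the next proof is Ancona's argument for minimality \cite{An}.

\begin{lem}\label{lem:strong}
For all $M$, $D$ and $\epsilon>0$ there is $n$ with the following property. Let $[x,y]$ and $[x,y']$ be $M$-Morse geodesics. Suppose that each passes within $D$ of $z$ and then within $D$ of $z'$, where $d(z,z')\ge n$. Then
\[
\big|\,(d_\mu(x,y)-d_\mu(x,y'))-(d_\mu(z,y)-d_\mu(z,y'))\,\big|\le\epsilon .
\]
\end{lem}

\begin{proof}
We may take $z=e$. We first claim that for each $w\in G$, the ratio of $\Gr(w,y)/\Gr(e,y)$ to $\Gr(w,y')/\Gr(e,y')$ tends to $1$ uniformly as $n\to\infty$.

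Otherwise, pass to a limit along counterexamples. We get distinct positive harmonic functions $\K,\K'$ with $\K(e)=\K'(e)=1$. The parts of the two geodesics after they pass $e$ converge to Morse rays at finite Hausdorff distance. Let $\gamma$ be one of them. By Lemma \ref{lem:ancona} and Fact \ref{fact:walk}(3), there is $C$ such that, for every $w$ and all $t$ large in terms of $w$,
\[
\K(w)\le Ce^{-d_\mu(w,\gamma(t))}\K(\gamma(t)),
\]
and the same holds for $\K'$.

Put $\K''=\K'-m\K$, where $m=\inf\K'/\K$. This function is nonnegative and harmonic. By Fact \ref{fact:walk}(4),
\[
\limsup_t\frac{\K''}{\K}(\gamma(t))\le C\inf_w\frac{\K''}{\K}(w)=0 .
\]
So $\K'/\K$ tends to its infimum along $\gamma$. By symmetry, so does $\K/\K'$. Hence $\K'/\K$ is constant and $\K=\K'$. This contradiction proves the claim.

By Lemma \ref{lem:ancona}, we can choose $R$ so that trajectories avoiding $B(R)$ contribute an arbitrarily small proportion of both $\Gr(x,y)$ and $\Gr(x,y')$. The other trajectories contribute $\sum_wF(w)\Gr(w,y)$ and $\sum_wF(w)\Gr(w,y')$. Here $F(w)$ is the probability that the walk from $x$ first enters $B(R)$ at $w$. Apply the claim to the finitely many $w\in B(R)$.
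\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

Assume that $h=\ell v$ and that $\psi$ is loxodromic on $X$. In this section, constants may depend on $\psi$ but not on $k$ or $n$. Fix a geodesic word for each element of $G$.

Call a sequence of sets $T_n\subseteq G$ \emph{large} if $\limsup_n\Prob(Z_n\in T_n)>0$. By Facts \ref{fact:walk}(1) and \ref{fact:MT}, a large sequence has the following property for every $\eta\in(0,1)$ and infinitely many $n$:
\begin{equation}\label{eqn:large}
\#\{x\in T_n:\ |x|\le(\ell+\eta)n,\ \|x\|\ge cn\}\ge e^{(\ell v-\eta)n}.
\end{equation}
This is the only use of the hypothesis $h=\ell v$.

We say that $u\in G$ is a \emph{$(k,E)$-occurrence} in $x$ if
\[
\|u\|+\|\psi^k\|+d_X(u\psi^ko,xo)\le\|x\|+E .
\]
Then $uo$ and $u\psi^ko$ lie in order near $[o,xo]$. Let $N_{k,E}(x)$ be the number of occurrences. When $k$ is large in terms of $E$, acylindricity gives:
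\begin{equation}\label{eqn:mult}
\text{at most $C(E)$ occurrences $u$ have $\|u\|$ in a given interval of length $1$.}
\end{equation}

Put $E_1=4E_0$, and enlarge $k_0$ so that \eqref{eqn:mult} holds for $E_1$ and all $k\ge k_0$. In Fact \ref{fact:glue}, the $m$ prefixes that precede a factor $\psi^k$ are $(k,E_1)$-occurrences in $y$, and their norms increase. Hence:
\begin{equation}\label{eqn:glue}
\text{a given $y$ arises from at most }(\#Q)^{2m+2}\binom{N_{k,E_1}(y)}{m}\text{ tuples }(x_0,\dots,x_m).
\end{equation}
We will also use the bounds $(a/m)^m\le\binom am\le(ea/m)^m$.

\subsection{The inequality $\tau_\mu\le v\tau_S$}

\begin{lem}\label{lem:insert}
There are $E$ and $c$ such that the following holds for all large $k$. If $(T_n)$ is large and $N_{k,E}(x)\le pn$ for all $x\in T_n$, then $p\ge c\,e^{-v|\psi^k|}$.
\end{lem}

\begin{proof}
Let $x$ be counted in \eqref{eqn:large}, and use heights for $[o,xo]$. The word geodesic for $x$ has length at most $(\ell+1)n$, and it crosses a row of at least $2c_1n$ intervals for some $c_1>0$. At least $c_1n$ of the crossings have length bounded by a constant. Their initial points lie in order at bounded distance from $[o,xo]$.

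Fix a small $\epsilon>0$ and choose $m=\lfloor\epsilon n\rfloor$ of these points. They cut the word into pieces $x_0,\dots,x_m$. Let $y$ be given by Fact \ref{fact:glue}. Then
\[
|y|\le(\ell+\eta)n+m(|\psi^k|+C)+C.
\]

We count the $(k,E_1)$-occurrences in $y$. By \eqref{eqn:mult}, at most $Ck(m+1)$ of them come within bounded distance of an inserted block or of an end of $[o,yo]$. Each of the others lies along a single piece $x_i$. Translate that piece back to its position in $x$. Its endpoints then lie in order near $[o,xo]$, so we obtain a $(k,E)$-occurrence in $x$, for a constant $E$ independent of $k$. For large $k$, different pieces give different occurrences. Therefore
\[
N_{k,E_1}(y)\le pn+Ck(m+1).
\]

The tuple $(x_i)$ determines $x$ and the chosen points. By \eqref{eqn:glue},
\[
e^{(\ell v-\eta)n}\Big(\frac{c_1n}{m}\Big)^m\le\#B\big((\ell+\eta)n+m(|\psi^k|+C)+C\big)\cdot C^{m+1}\Big(\frac{pn+Ck(m+1)}{m}\Big)^m .
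\]
Take $n$-th roots, let $n\to\infty$, and then let $\eta\to0$. The factors $e^{\ell v}$ cancel, leaving $c_1\le Ce^{v|\psi^k|}(p+Ck\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

\begin{lem}\label{lem:upper}
For all $E$ and $\epsilon>0$, and all large $k$, we have $\E N_{k,E}(Z_n)\le(n+1)e^{-(\tau_\mu(\psi)-\epsilon)k}$ for every $n$.
\end{lem}

\begin{proof}
Use heights for $[o,Z_no]$. Given an occurrence $u$, let $i$ and $j$ be the first times at which the height of the walk reaches $\theta(u)$ and $\theta(u\psi^k)$. By \eqref{eqn:mult}, each $i$ corresponds to boundedly many $u$. Let $K$ be a large integer. Call $u$ \emph{slow} if $j>i+Kk$, and \emph{fast} otherwise.

If $u$ is slow and $i'=i+Kk$, then $\theta(Z_{i'})-\theta(Z_i)\le k\|\psi\|$. On the other hand, the identity $\theta(g)=\|g\|-\langle e,Z_n\rangle_g$ gives
\[
\theta(Z_{i'})-\theta(Z_i)\ge\|Z_i^{-1}Z_{i'}\|-2\langle e,Z_{i'}\rangle_{Z_i}-\langle e,Z_n\rangle_{Z_{i'}} .
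\]
By Fact \ref{fact:MT} and independence of increments, for a given $i$ these inequalities hold together with probability at most $Ce^{-cKk}$, once $K$ is large. Fix $K$ so that $cK>\tau_\mu(\psi)$. The expected number of slow occurrences is then at most $C(n+1)e^{-\tau_\mu(\psi)k}$.

Now let $u$ be fast, and fix a small $\eta>0$. A row in $[\theta(u)+A,\theta(u)+\eta k]$ has at least $c\eta k$ intervals, all crossed between times $i$ and $j$. So the walk crosses one of them in at most $K/(c\eta)$ steps. The path $(u\psi^t)_{0\le t\le k}$ crosses the same interval in boundedly many steps, at a time $t\le C\eta k$. By Lemma \ref{lem:cross}, $Z_a\in u\psi^tB(R)$ for some $a$, where $R$ does not depend on $k$. The same argument at the other end gives $b>a$ with $Z_b\in u\psi^{t'}B(R)$ and $t'\ge(1-C\eta)k$. Thus
\[
Z_a^{-1}Z_b\in B(R)\psi^sB(R)\quad\text{for some }s\in[(1-2C\eta)k,\,k].
\]
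Each pair $(a,b)$ accounts for at most $k\,\#B(R)$ occurrences. By subadditivity, $\Gr(e,\psi^s)\le\Gr(e,e)e^{-s\tau_\mu(\psi)}$. Summing over $a$ and $s$, the expected number of fast occurrences is at most
\[
C_R\,nk^2e^{-(1-2C\eta)k\tau_\mu(\psi)}.
\]
Take $\eta$ small and then $k$ large.
\end{proof}

By Lemma \ref{lem:upper} and Markov's inequality, Lemma \ref{lem:insert} applies with $p=3e^{-(\tau_\mu(\psi)-\epsilon)k}$. Letting $k\to\infty$ and then $\epsilon\to0$ gives $\tau_\mu(\psi)\le v\tau_S(\psi)$.

\subsection{The inequality $\tau_\mu\ge v\tau_S$}

Let $N'_{k,R}(x)$ be the largest number of disjoint subwords of the geodesic word for $x$ that represent elements of $B(R)\psi^{\pm k}B(R)$.

\begin{lem}\label{lem:lower}
There are $R$ and $c$ such that, for all large $k$, the sets
\[
T_n=\{x:N'_{k,R}(x)\ge c\,k^{-2}\,\Gr(e,\psi^k)\,n\}
\]
form a large sequence.
\end{lem}

\begin{proof}
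By Fact \ref{fact:walk}(2) and (3), trajectories of at most $Ck$ steps carry half of $\Gr(e,\psi^k)$. So there is $t_k\le Ck$ with
\[
q:=\mu^{*t_k}(\psi^k)\ge\Gr(e,\psi^k)/(Ck).
\]
For $0\le i\le n-t_k$, consider the past $W^-_t=Z_i^{-1}Z_{i-t}$ and the future $W^+_t=Z_{i+t_k}^{-1}Z_{i+t_k+t}$. Call $i$ \emph{good} if $Z_{i+t_k}=Z_i\psi^k$ and
\[
\|W^\pm_t\|\ge t/r-r,\qquad\langle\psi^{\mp j},W_t^\pm\rangle_e\le r
\]
for all $j\ge0$ and all $t$ in range. By Fact \ref{fact:MT}, we can fix $r$ so that the conditions on the past and those on the future each have probability at least $1/2$. By independence, $i$ is good with probability at least $q/4$. The number of good times is at most $n$. So for large $n$, it is at least $qn/16$ with probability at least $q/16$.

Let $i$ be good. Replace the part of the walk between times $i$ and $i+t_k$ by $Z_i,Z_i\psi,\dots,Z_i\psi^k$. We claim that the resulting path satisfies the hypotheses of Lemma \ref{lem:anchor} at $Z_i$, with a constant independent of $k$. Indeed,
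\[
\|\psi^kW_t^+\|\ge\|\psi^k\|+\|W_t^+\|-2r,\qquad \langle\psi^kW^+_t,\psi^k\rangle_e\ge\|\psi^k\|-r.
\]
For large $k$, the second inequality and hyperbolicity give $\langle W^-_s,\psi^kW_t^+\rangle_e\le r+O(\delta)$. This proves the claim, and the same holds at $Z_i\psi^k$. So the geodesic for $Z_n$ passes within $R$ of both points, and the subword between them represents an element of $B(R)\psi^{\pm k}B(R)$.

If $i$ is good and $i'\ge i+C'k$, then the bound on $\|W^+_t\|$ gives $d(Z_i,Z_{i'})>2|\psi^k|+6R$, provided $C'$ is large. Hence good times that are $C'k$ apart give disjoint subwords.
\end{proof}

\begin{lem}\label{lem:delete}
For every $R$ there is $C$ such that the following holds for all $k$. If $(T_n)$ is large and $N'_{k,R}(x)\ge pn$ for all $x\in T_n$, then $p\le Ce^{-v|\psi^k|}$.
\end{lem}

\begin{proof}
Assume $p>0$. Let $x$ be counted in \eqref{eqn:large}, and fix at least $pn$ disjoint subwords as in the definition. Remove $m=\lfloor pn/2\rfloor$ of them. Join the remaining pieces $x_0,\dots,x_m$ by Fact \ref{fact:glue}, this time with the fixed exponent $k_0$. The result $y$ satisfies
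\[
|y|\le(\ell+\eta)n-m(|\psi^k|-C)+C.
\]
In particular $|y|\le Cn$, so $N_{k_0,E_1}(y)\le Cn$ by \eqref{eqn:mult}.

Each removed subword represents one of at most $2(\#B(R))^2$ elements. These elements and the tuple $(x_i)$ determine $x$ and the choice of subwords. By \eqref{eqn:glue},
\[
e^{(\ell v-\eta)n}\Big(\frac{pn}{m}\Big)^m\le\#B\big((\ell+\eta)n-m(|\psi^k|-C)+C\big)\cdot C^{m+1}\Big(\frac nm\Big)^m .
\]
Take $n$-th roots, let $n\to\infty$, and then let $\eta\to0$.
\end{proof}

Lemmas \ref{lem:lower} and \ref{lem:delete} give $\Gr(e,\psi^k)\le Ck^2e^{-v|\psi^k|}$ for all large $k$. Hence $\tau_\mu(\psi)\ge v\tau_S(\psi)$, and Theorem \ref{thm:rigid} is proved. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We can choose $X$ and a loxodromic element $\varphi$ whose maximal virtually cyclic subgroup is the direct product of $\langle\varphi\rangle$ with a finite group \cite[Lemma 5.6]{Hu}. Then $a\varphi^+\ne\varphi^-$ for every $a\in G$.

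\begin{lem}\label{lem:period}
There is an integer $q\ge1$ such that the following hold for every $a\in G$.
\begin{enumerate}
\item For all large $n$, the element $a\varphi^n$ is loxodromic and $\tau_S(a\varphi^n)\in\frac1q\Z$.
\item As $n\to\infty$, we have $\tau_\mu(a\varphi^n)=d_\mu(\varphi^{-n},a\varphi^n)-d_\mu(e,\varphi^n)+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\psi=a\varphi^n$. Let $P$ be the $\psi$-periodic path that reads a geodesic word for $a$, then a \emph{block} of $n$ steps $\varphi$, and so on. Since $a\varphi^+\ne\varphi^-$, the local-to-global principle shows that the orbit of $P$ is a quasi-geodesic for large $n$. Its constants depend on $a$ but not on $n$. So $\psi$ is loxodromic, and Lemma \ref{lem:criterion} applies to the subpaths of $P$ uniformly in $n$.

(1) Let $p$ be the middle vertex of a block. For $n$ large in terms of $a$, the hypotheses of Lemma \ref{lem:anchor} hold at $p$ with $r$ \emph{independent of $a$}. Indeed, each copy of $a$ costs an amount of progress in $X$ that depends only on $a$, and it is preceded by at least $\lfloor n/2\rfloor$ steps $\varphi$. Also, a geodesic of $X$ between points of the orbit on either side of $p$ passes near $po$, with a bound that does not involve $a$, because the block is long.

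So there is $R$, independent of $a$, such that every geodesic from $p$ to $\psi^jp$ meets each $\psi^iB$ with $0\le i\le j$, where $B=B(p,R)$. In particular, the numbers $d_i=d(p,\psi^ip)$ satisfy $d_{i+1}\ge d_i+d_1-2R$. For large $n$ we have $d_1>4R$, so the balls are met in order. Therefore
\[
d_j=\min\Big\{\sum_{i<j}d(b_i,\psi b_{i+1}):\ b_i\in B,\ b_0=b_j=p\Big\}.
\]
Consider the complete directed graph on $B$, with loops, in which $(b,b')$ has the integer weight $d(b,\psi b')$. The formula shows that $\tau_S(\psi)$ is the least mean weight of a simple cycle in this graph. We may take $q=(\#B(R))!$.

(2) The $j$-th block runs from $z_j=\psi^j\varphi^{-n}$ to $z'_j=\psi^j$. Apply Lemma \ref{lem:strong} with $x=z_0$, $y=z'_{j+1}$, $y'=z'=z_j'$ and $z=z_j$. Uniformly in $j\ge0$, we get
\[
d_\mu(z_0,z'_{j+1})-d_\mu(z_0,z'_j)=d_\mu(\varphi^{-n},a\varphi^n)-d_\mu(e,\varphi^n)+o(1).
\]
Now average over $j$.
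\end{proof}

Theorem \ref{thm:main} follows from the next proposition and the remark after Definition \ref{dfn:chain}.

\begin{prop}\label{prop:chain}
If $G$ has Morse chains, then $h<\ell v$.
\end{prop}

\begin{proof}
Suppose that $h=\ell v$, and put $\kappa=v/q>0$. By Theorem \ref{thm:rigid} and Lemma \ref{lem:period}, for all $g,g',y\in G$,
\begin{equation}\label{eqn:quant}
\operatorname{dist}\big(d_\mu(g\varphi^{-n},y\varphi^n)-d_\mu(g'\varphi^{-n},y\varphi^n),\ \kappa\Z\big)\longrightarrow0\qquad(n\to\infty).
\end{equation}
We will show that this difference changes slowly along a Morse chain, yet changes by a large amount overall.

Let $M$ and $T_0$ be as in Definition \ref{dfn:chain}. We choose a large number $T$, then a much larger $T'$ and a chain $y_0,\dots,y_m$ for $T'$, and finally $n$. The constants $C$ below depend on none of these choices.

Fix $s\in G$ that fixes neither $\varphi^+$ nor $\varphi^-$. The rays $(\varphi^j)_{j\ge0}$ and $(s\varphi^j)_{j\ge0}$ are Morse and diverge. By Fact \ref{fact:morse}(2), a given point of $G^M$ has bounded Gromov product with all points of at least one of them. The same holds for negative powers. Let $g$ be the point at distance $T$ from $e$ on a Morse geodesic $[e,y_0]$. We can then choose $s_i,s',s''\in\{e,s\}$ so that, for all $n$, the elements
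\[
w_i=y_is_i\varphi^n,\qquad x_1=gs'\varphi^{-n},\qquad x_2=s''\varphi^{-n}
\]
satisfy $(e,w_i)_{y_i}\le C$, $(e,x_1)_g\le C$ and $(x_2,y_0)_e\le C$.

All these elements lie in one set $G^{M'}$, where $M'$ depends only on $M$, $\varphi$ and $s$. Let $\delta_1$ be its hyperbolicity constant. For a suitable constant $C_1$,
\[
(w_i,w_{i+1})_e\ge T'-C_1,\quad(x_1,w_0)_e\ge T-C_1,\quad(x_1,w_m)_e\le C_1,\quad(x_1,x_2)_e\le C_1 .
\]

Put $t_i=(x_1,w_i)_e$ and $T_1=C_1+3\delta_1+1$. Let $\beta$ be the first index with $t_\beta\le T_1$. Let $\alpha$ be the last index before $\beta$ with $t_\alpha\ge T-C_1$. By hyperbolicity, $t_{i\pm1}\ge\min(t_i,T'-C_1)-\delta_1$. Hence, for $\alpha\le i\le\beta$,
\[
T_1-\delta_1\le t_i\le T-C_1+\delta_1,\qquad(x_2,w_i)_e\le C_1+\delta_1 .
\]

Now put $\Lambda_i=d_\mu(x_1,w_i)-d_\mu(x_2,w_i)$. Let $\alpha\le i<\beta$. The four geodesics from $x_1,x_2$ to $w_i,w_{i+1}$ are uniformly Morse. They all pass near the two points of $[e,w_i]$ at distances $T+C$ and $T'-C$ from $e$. We apply Lemma \ref{lem:strong} with $x=x_1$ and with $x=x_2$. If $T'$ is large enough in terms of $T$, this gives
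\[
|\Lambda_i-\Lambda_{i+1}|\le\kappa/4,
\]
whatever $n$ is. By \eqref{eqn:quant}, we can choose $n$ so that every $\Lambda_i$ is within $\kappa/4$ of $\kappa\Z$. Consecutive $\Lambda_i$ with $\alpha\le i\le\beta$ then have the same nearest point in $\kappa\Z$. Hence $|\Lambda_\alpha-\Lambda_\beta|\le\kappa/2$.

On the other hand, let $u$ and $u'$ be the points of $[e,x_1]$ at distances $T_1$ and $T-C_1$ from $e$. The geodesic $[x_1,w_\beta]$ passes near $u'$ and then near $u$, while $[x_2,w_\beta]$ passes near $u$. The geodesic $[x_2,w_\alpha]$ passes near $u$ and then near $u'$, while $[x_1,w_\alpha]$ passes near $u'$. By Lemma \ref{lem:ancona},
\begin{align*}
\Lambda_\beta&=d_\mu(x_1,u')+d_\mu(u',u)-d_\mu(x_2,u)+O(1),\\
\Lambda_\alpha&=d_\mu(x_1,u')-d_\mu(u,u')-d_\mu(x_2,u)+O(1).
\end{align*}
Thus $\Lambda_\beta-\Lambda_\alpha\ge cT-C$. This is a contradiction for large $T$.
\end{proof}

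\section{Proof of Theorem \ref{thm:out}}\label{sec:out}

Let $G=\Out(F_N)$ with $N\ge4$. In this section $X$ is the free factor graph $\FF$, and we do not assume that the action is acylindrical. The graph is hyperbolic, and fully irreducible elements are WPD loxodromics on it \cite{BF}. Hence $G$ is acylindrically hyperbolic \cite{Os}. By Proposition \ref{prop:chain}, it remains to construct Morse chains.

We use two further facts. The first concerns Outer space $CV_N$, its Lipschitz metric $d_{CV}$, and shadows in $\FF$.

\begin{fact}\label{fact:outer}\
\begin{enumerate}
\item \cite[Theorem 4.1]{DT} Suppose that a quasi-geodesic in a thick part of $CV_N$ has a parametrized quasi-geodesic shadow. Then every geodesic with the same endpoints is uniformly thick, lies at uniformly bounded Hausdorff distance from it, and has a parametrized quasi-geodesic shadow.
\item \cite[Proposition 7.2]{BF}, \cite[Lemma 4.2]{DT} Let $(Y_t)$ be a folding path, and suppose that $d_{CV}(Y,Y')\le d_{CV}(Y,Y_t)$ for all $t$. Then the shadows of $Y$ and $Y'$ have uniformly close nearest point projections to the shadow of $(Y_t)$.
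\end{enumerate}
\end{fact}

As in \cite{ADT}, this implies \eqref{eqn:contract} for every path $P$ in $G$ whose orbit in $\FF$ is a quasi-geodesic, with uniform data. Indeed, join the ends of the orbit of $P$ in $CV_N$ by a standard geodesic, which is a segment in one simplex followed by a folding path. By (1), the first part has bounded length and the folding path is Hausdorff close to the orbit. The action on $CV_N$ is proper. So if $d(g,g')\le K$ and $d(g,P)$ is large in terms of $K$, then (2) applies to the orbit points of $g$ and $g'$. Thus Lemma \ref{lem:criterion} is available.

\begin{fact}[{\cite[Theorem 1.1 and Section 4]{BR}, \cite{Ha}}]\label{fact:boundary}
There is a continuous equivariant map from the space of arational trees onto $\partial\FF$. It identifies two trees exactly when their dual laminations agree. The tree dual to an arational measured foliation on a once-punctured surface with fundamental group $F_N$ is arational.
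\end{fact}

\subsection*{Two boundary maps}
Let $\Sigma$ be the closed non-orientable surface of genus $N$. Since $N\ge4$, it carries a pseudo-Anosov homeomorphism $f$, for instance by Penner's construction \cite{Pe}. Give $\Sigma$ the associated flat metric. The map $f$ stretches the leaves of the unstable foliation $\mathcal W^u$ by $\lambda>1$, and contracts those of the stable foliation $\mathcal W^s$ by the same factor. Both foliations are minimal and have no saddle connections.

Fix a basepoint $*\in\Sigma$, a lift of it to the universal cover $\widetilde\Sigma$, and an identification $\pi_1(\Sigma\setminus\{*\})=F_N$. Let $x\in\widetilde\Sigma$ have image $\bar x\in\Sigma$. Pushing $*$ along the projection of a path from its lift to $x$ gives a homeomorphism $k_x:(\Sigma,*)\to(\Sigma,\bar x)$, well defined up to isotopy.

Let $\Gamma$ be the group of all lifts to $\widetilde\Sigma$ of powers of $f$. To a lift $g$ of $f^j$ we assign the class of $k_{gx}^{-1}f^jk_x$, which does not depend on $x$. By the Birman exact sequence, this gives embeddings
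\[
\Gamma\hookrightarrow\Mod(\Sigma,*)\hookrightarrow\Out(F_N).
\]

Regard $\mathcal W^s$ and $\mathcal W^u$ as measured foliations of $\Sigma\setminus\{\bar x\}$, and pull them back by $k_x$. Marking $\bar x$ creates at most one saddle connection in each foliation, and no cycle of them. So both foliations are arational. By Fact \ref{fact:boundary}, their dual trees define points $\xi^s(x),\xi^u(x)\in\partial\FF$.

\begin{lem}\label{lem:xi}
The maps $\xi^s,\xi^u:\widetilde\Sigma\to\partial\FF$ are continuous and $\Gamma$-equivariant, and $\xi^s(x)\ne\xi^u(x)$ for every $x$. Moreover, $\xi^s$ is non-constant on some unstable segment, and $\xi^u$ is non-constant on some stable segment.
\end{lem}

\begin{proof}
Equivariance holds because $f$ rescales both foliations. For continuity, fix a conjugacy class in $F_N$. Its translation length in either tree is the transverse measure of its flat geodesic representative. Locally in $x$, this representative has bounded length, so it passes near $\bar x$ a bounded number of times. Moving $x$ by $\epsilon$ therefore changes the translation length by $O(\epsilon)$.

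A generic stable leaf belongs to the dual lamination of the stable tree. It is transverse to $\mathcal W^u$ and maps onto a line in the unstable tree, so it does not belong to the dual lamination of that tree. Hence $\xi^s(x)\neq\xi^u(x)$.

Sliding the puncture along a stable leaf does not change intersection numbers with $\mathcal W^s$. So $\xi^s$ is constant on stable segments. If it were also constant on all unstable segments, it would be constant, and $\Gamma$ would fix a point of $\partial\FF$. Choose $g\in\Gamma$ that lifts a positive power of $f$ and has a fixed point in $\widetilde\Sigma$. It is pseudo-Anosov on $\Sigma\setminus\{*\}$, hence fully irreducible \cite{BH}, hence a WPD loxodromic. The stabilizer of an endpoint of such an element is virtually cyclic \cite{BFu}. This is a contradiction, since $\Gamma$ contains $\pi_1(\Sigma)$. The argument for $\xi^u$ is symmetric.
\end{proof}

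\subsection*{A family of Morse rays}
Fix a short non-singular unstable segment $[x^-,x^+]$ with $\xi^s(x^-)\ne\xi^s(x^+)$. Let $\Delta\subseteq\widetilde\Sigma$ be a bounded set that contains this segment and meets each $\pi_1(\Sigma)$-orbit exactly once.

For $x\in\Delta$ and $n\in\Z$, let $g_n(x)$ be the unique lift of $f^{-n}$ with $x\in g_n(x)\Delta$. Then $g_0(x)=e$ and
\begin{equation}\label{eqn:cocycle}
g_{n+j}(x)=g_n(x)\,g_j\big(g_n(x)^{-1}x\big).
\end{equation}
Since $g_1$ takes finitely many values, the sequences $(g_n(x))_n$ are paths with uniformly bounded steps.

\begin{lem}\label{lem:rays}
The orbit of $(g_n(x))_{n\ge0}$ in $\FF$ is a quasi-geodesic ray converging to $\xi^s(x)$, with constants independent of $x\in\Delta$.
\end{lem}

\begin{proof}
We first show that $\langle g_n(x),\xi^s(x)\rangle_e\to\infty$ as $n\to\infty$, uniformly in $x$.

Take a thin flow box around $[x^-,x^+]$. By continuity, the values of $\xi^s$ at the two ends of any unstable segment crossing it have bounded Gromov product. By minimality, there is $L$ such that every $y\in\Delta$ is the start of an unstable segment of length at most $L$ that crosses a $\pi_1(\Sigma)$-translate of the box. Only finitely many translates arise. So this segment contains points $y',y''$ with
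\[
\langle\xi^s(y'),\xi^s(y'')\rangle_e\le C.
\]

Apply this to $y=g^{-1}x$, where $g=g_n(x)$. The points $gy'$ and $gy''$ are within $L\lambda^{-n}$ of $x$. By uniform continuity on compact sets, $\xi^s(gy')$ and $\xi^s(gy'')$ both tend to $\xi^s(x)$, uniformly in $x$. Their Gromov product at $go$ is at most $C$, so $go$ is close to a quasi-geodesic line joining them. This proves the assertion. Symmetrically, $\langle g_{-n}(x),\xi^u(x)\rangle_e\to\infty$ uniformly.

By Lemma \ref{lem:xi} and compactness, $\langle\xi^u(x),\xi^s(x)\rangle_e$ is bounded on $\Delta$. Hence there is $C$ such that, for all large $m$ and all $x\in\Delta$,
\[
\langle g_{-m}(x),g_m(x)\rangle_e\le C,
\]
while $\|g_{\pm m}(x)\|\to\infty$ uniformly. Fix a large $m$. By \eqref{eqn:cocycle}, the sequence $(g_{jm}(x)o)_j$ has long steps and bounded Gromov products at every vertex. The local-to-global principle shows that it is a uniform quasi-geodesic.
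\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:out}]
By Lemmas \ref{lem:rays} and \ref{lem:criterion}, there is $M$ such that $g_n(x)\in G^M$ for all $x\in\Delta$ and $n\ge0$. Moreover, $|g_n(x)|\ge cn-C$, and a geodesic $[e,g_n(x)]$ is uniformly Hausdorff close to $(g_j(x))_{0\le j\le n}$.

Given $n$, subdivide $[x^-,x^+]$ by points $x^-=x_0,\dots,x_m=x^+$ at spacing at most $\lambda^{-n}$. Put $y_i=g_n(x_i)$. Lifts of $f^n$ are $\lambda^n$-Lipschitz. So the deck transformation $y_i^{-1}y_{i+1}$ carries a point of $\Delta$ to within distance $1$ of $\Delta$. It therefore lies in a fixed finite set, and
\[
(y_i,y_{i+1})_e\ge cn-C.
\]

The rays $(g_j(x^-))$ and $(g_j(x^+))$ have quasi-geodesic orbits in $\FF$ with distinct endpoints. So they are close in $G$ only for a bounded time, and $(y_0,y_m)_e$ is bounded independently of $n$. Thus $\Out(F_N)$ has Morse chains, and Proposition \ref{prop:chain} applies.
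\end{proof}

\end{document}
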